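# Products of curves over $p$-adic local fields with infinite torsion in the Chow group of $0$-cycles

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth projective surface over a finite extension $K$ of $\mathbb Q_p$. For each prime $\ell$, the group $\mathrm{CH}_0(X)[\ell^\infty]$ is the sum of a finite group and finitely many copies of $\mathbb Q_\ell/\mathbb Z_\ell$. We write $c_\ell(X)$ for the number of copies. Asakura and Saito [AS] found surfaces with $c_\ell>0$ for $\ell\ne p$, and Asakura [A] found a quintic with $c_p>0$. These are generic members of large families of hypersurfaces (the quintic has 43 algebraically independent parameters), and they have good reduction of a carefully chosen kind. In the other direction, the torsion is finite if $H^2(X,\mathcal O_X)=0$ [CTR], and $c_\ell=0$ for $\ell\neq p$ if $X$ is a product of two elliptic curves with good reduction [Sp].

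We show that infinite torsion already occurs on the product of an elliptic curve and a curve of genus two. One transcendental parameter is enough, and for $\ell=p$ the reduction can be arbitrary.

**Theorem 1.0.1** (Theorem 4.3.1). *Let $E/K$ be an elliptic curve with transcendental $j$-invariant. Let $C/K$ be a curve of genus $g\ge2$ whose Jacobian $J$, over $\overline K$, is defined over $\overline{\mathbb Q}$ and has no elliptic factor. Put $X=E\times C$.*

1. *We have $c_p(X)\ge 3g\,[K:\mathbb Q_p]$.*
2. *Suppose that $E$ and $C$ have good reduction, and let $r$ be the rank of $\mathrm{Hom}(E_{\mathbb F},J_{\mathbb F})$ over the residue field $\mathbb F$. Then $c_\ell(X)=r$ for all $\ell\ne p$. If $p\ge5$, then $c_p(X)\le 3g\,[K:\mathbb Q_p]+r$.*

For instance, for every $p$ the explicit surface
$$(\mathbb G_m/p^{\mathbb Z})\times\{y^2=x^5+1\}$$
over $\mathbb Q_p$ has infinite $p$-primary torsion. We also obtain surfaces and abelian threefolds over $\mathbb Q_p$ whose $\mathrm{CH}_0$ contains $\mathbb Q/\mathbb Z$. Moreover, every curve not defined over $\overline{\mathbb Q}$ is a factor of a surface with infinite torsion (§4.4).

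The main ingredient is a theorem on arbitrary surfaces.

**Theorem 1.0.2** (Theorem 3.1.1). *For every smooth projective surface $X/K$, the classes in $H^3(X,\mathbb Q_p(2))$ supported on curves map onto a subspace of $H^1(K,H^2(\overline X,\mathbb Q_p(2)))$ containing the Bloch–Kato group $H^1_e$. In particular, $\mathrm{CH}_0(X)[p^\infty]$ can be finite only if $H^1_e$ lies in the span of the regulators of $\mathrm{CH}^2(X,1)$.*

Here is the idea. By Bloch's exact sequence, $c_\ell(X)$ measures the classes supported on curves modulo regulators. In [AS] and [A] such classes are detected by divisors on the special fibre, so the lower bounds cannot exceed its Picard number. Our classes come, as in [A], from $p$-adic linear relations among the nodes of a curve, but we detect them by duality. A class orthogonal to all of them yields an $\Omega^1_X$-torsor with a section along each curve. Shimizu's monodromy theorem [Sh], used as in [Be] and [BS], shows that these sections have integral zero around small polygons. They therefore glue analytically near a point. An argument in the spirit of [HM] then makes the glued section algebraic and global.

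It remains to kill the regulators. For $E\times C$, the relevant Galois cohomology group over a finitely generated field is zero, by weights and Faltings' isogeny theorem. The contrast between algebraic and transcendental data on a product was exploited earlier, to prove non-vanishing of cycles, in [RS] and [GGP]. For $\ell\ne p$ we produce classes as in [AS].

We do not settle whether the torsion is finite for surfaces defined over $\overline{\mathbb Q}$. Our examples are defined in transcendence degree one.

The plan is the following. After the preliminaries of §2, we prove Theorem 1.0.2 in §3 and apply it to products of curves in §4.

## 2. Preliminaries

Cohomology is continuous étale cohomology unless marked otherwise, and a bar denotes base change to an algebraic closure. Smooth projective varieties are assumed geometrically connected. We write $V_\ell A$ for the rational Tate module of an abelian variety $A$.

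### 2.1 Bloch's exact sequence

Let $X/K$ be a smooth projective surface, and let $NH^3\subset H^3$ denote the classes that vanish outside some curve. There is an exact sequence of finite groups (see [A, §2.2])
$$0\to \mathrm{CH}^2(X,1)/\ell^n\to NH^3(X,\mathbb Z/\ell^n(2))\to \mathrm{CH}_0(X)[\ell^n]\to0,$$
whose middle term equals $\mathrm{CH}^2(X,1;\mathbb Z/\ell^n)$. Put
$$N_\ell=\mathbb Q\otimes\varprojlim_n NH^3(X,\mathbb Z/\ell^n(2))\subset H^3(X,\mathbb Q_\ell(2)),$$
and let $R_\ell\subset N_\ell$ be the span of the regulators of elements of $\mathrm{CH}^2(X,1)$. Passing to the limit gives
$$c_\ell(X)=\dim N_\ell/R_\ell. \tag{2.1.1}$$

Put $W_\ell=H^2(\overline X,\mathbb Q_\ell(2))$. An abelian variety over $K$ has finitely many rational torsion points, so $H^0(K,V_\ell\mathrm{Alb}_X)=0$. Its dual $H^2(K,H^1(\overline X,\mathbb Q_\ell(1)))$ vanishes as well. The Hochschild–Serre spectral sequence therefore gives a surjection and an inclusion
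$$\rho:H^3(X,\mathbb Q_\ell(2))\to H^1(K,W_\ell),\qquad H^1(K,H^2(\overline X,\mathbb Q_\ell(1)))\subset H^3(X,\mathbb Q_\ell(1)).$$
They are transposes of each other under Poincaré–Tate duality. The inclusion exists for smooth projective varieties of any dimension.

### 2.2 The Bloch–Kato exponential

Let $V$ be a de Rham representation of $G_K$. We recall the following from [BK, §3]. The map $\exp:D_{\rm dR}(V)\to H^1(K,V)$ has image $H^1_e(K,V)$ and kernel $F^0D_{\rm dR}(V)+D_{\rm cris}(V)^{\varphi=1}$. The transpose of the exponential of $V^\vee(1)$ is a map
$$\exp^*:H^1(K,V)\to F^0D_{\rm dR}(V)$$
with kernel $H^1_g(K,V)$. In particular, if $K=\mathbb Q_p$ then
$$\langle I,\exp^*c\rangle=0\qquad\text{for } I\in D_{\rm cris}(V^\vee(1))^{\varphi=1},\ c\in H^1(\mathbb Q_p,V). \tag{2.2.1}$$

### 2.3 De Rham local systems

Let $T$ be a smooth variety over $\mathbb Q_p$. For a smooth proper $T$-scheme, the relative $p$-adic étale cohomology is a de Rham local system. Its $D_{\rm dR}$ is the relative de Rham cohomology with the Hodge filtration and the Gauss–Manin connection [Sc, Theorem 8.8].

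The comparison map is induced by maps of complexes of sheaves that are functorial in the scheme. By the five lemma, the same statement holds for the total cohomology of a finite complex of smooth proper $T$-schemes, whose differentials are integral combinations of morphisms. It is compatible with maps of such complexes and with passage to fibres. The Hodge spectral sequence of such a complex degenerates [D1].

**Theorem 2.3.1** (Shimizu). *Let $\mathbb L$ be obtained from a de Rham $\mathbb Z_p$-local system on $T$ by inverting $p$, and let $b_0\in T(\mathbb Q_p)$. For $b\in T(\mathbb Q_p)$ near $b_0$, the parallel transport $D_{\rm dR}(\mathbb L_{b_0})\to D_{\rm dR}(\mathbb L_b)$ is induced by an isomorphism $D_{\rm pst}(\mathbb L_{b_0})\cong D_{\rm pst}(\mathbb L_b)$ of $(\varphi,N,G_{\mathbb Q_p})$-modules. In particular it preserves $D_{\rm cris}^{\varphi=1}$.*

Indeed, $\mathbb L$ is potentially horizontal semistable near $b_0$ [Sh, §§7, 9], and both modules are specializations of its horizontal $D_{\rm pst}$. See also [BS, §3].

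## 3. Classes supported on curves

### 3.1 Statement and reduction to $\mathbb Q_p$

**Theorem 3.1.1.** *Let $X/K$ be a smooth projective surface. As $\Gamma$ runs over the closed curves in $X$, the images of $H^3_\Gamma(X,\mathbb Q_p(2))$ span a subspace of $H^1(K,W_p)$ containing $H^1_e(K,W_p)$. Hence $\rho(N_p)\supset H^1_e(K,W_p)$.*

**Corollary 3.1.2.** *If $c_p(X)=0$, then $\rho(R_p)\supset H^1_e(K,W_p)$. If $V$ is a quotient of $W_p$ such that $R_p$ maps to zero in $H^1(K,V)$, then $c_p(X)\ge\dim H^1_e(K,V)$.*

*Proof.* Use (2.1.1). The map $H^1_e(K,W_p)\to H^1_e(K,V)$ is onto because $D_{\rm dR}(W_p)\to D_{\rm dR}(V)$ is. ∎

We say that $c\in H^1(K,H^2(\overline X,\mathbb Q_p(1)))\subset H^3(X,\mathbb Q_p(1))$ *vanishes on curves* if its restriction to every closed curve is zero. Its pull-back to any proper scheme of dimension at most one is then zero. Since $H^3_\Gamma(X,\mathbb Q_p(2))$ is dual to $H^3(\Gamma,\mathbb Q_p(1))$, Theorem 3.1.1 is equivalent to the following.

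**Proposition 3.1.3.** *If $c$ vanishes on curves, then $\exp^*c=0$.*

We first reduce to the case where $K=\mathbb Q_p$ and $X(\mathbb Q_p)\ne\emptyset$. A finite extension of $K$ preserves the hypothesis and detects the conclusion, so assume $X(K)\ne\emptyset$.

Let $Z=\mathrm{Res}_{K/\mathbb Q_p}X$, with its projection $e:Z_K\to X$. The corestriction $c'\in H^3(Z,\mathbb Q_p(1))$ of $e^*c$ vanishes on curves, since corestriction commutes with base change. It is the image of $c$ under Shapiro's isomorphism and the Künneth inclusion $\mathrm{Ind}_K^{\mathbb Q_p}H^2(\overline X)\subset H^2(\overline Z)$.

Choose a smooth surface $S\subset Z$ through a rational point, cut out by ample divisors. Then $H^2(\overline Z)\to H^2(\overline S)$ is injective. Shapiro's isomorphism respects $H^1_g$, and $D_{\rm dR}$ preserves injections. So it suffices to treat $(S,c'|_S)$.

For the rest of §3, let $K=\mathbb Q_p$ and $X(\mathbb Q_p)\neq\emptyset$, and put
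$$\omega=\exp^*c\in F^1H^2_{\rm dR}(X)=H^2(X,\Omega_X^{\ge1}).$$
A Čech cocycle for $\omega$ defines an $\Omega^1_X$-torsor $\mathcal T$ and a map $\kappa:\mathcal T\to\Omega^2_X$ with $\kappa(s+\eta)=\kappa(s)+d\eta$. Call a section $s$ *flat* if $\kappa(s)=0$. We must show that $\mathcal T$ has a global flat section. For a smooth curve $C\subset X$, let $\mathcal T_C$ be the $\Omega^1_C$-torsor induced by $\mathcal T$.

Let $H$ be three times a very ample divisor, and let $g\ge1$ be the genus of the smooth members of $|H|$. Choose a smooth member $D_0$ through a rational point. It has infinitely many rational points, so we can fix $x\in D_0(\mathbb Q_p)$ that is not a Weierstrass point.

Choose sections $\phi_0,\phi_1,\phi_2$ of $\mathcal O(H)$ such that $\phi_0(x)\ne0$, $\phi_2$ defines $D_0$, and $\phi_1$ defines a smooth curve meeting $D_0$ transversally at $x$. Then $u=\phi_1/\phi_0$ and $v=\phi_2/\phi_0$ are coordinates on an open polydisc $U=\{|u|,|v|<\varepsilon\}\subset X^{\rm an}$ centred at $x$. The Poincaré lemma on $U$ provides a flat analytic section $s_U$ of $\mathcal T|_U$.

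### 3.2 Polygons

A *polygon* $\gamma$ consists of vertices $x_i\in X(\mathbb Q_p)$ and smooth sides $C_i\in|H|$, indexed by $i\in\mathbb Z/m$, with $x_i,x_{i+1}\in C_i$. Repetitions are allowed. In either cohomology theory, define $R\Gamma(X,\gamma)$ as the total complex of
$$R\Gamma(X)\to\bigoplus_iR\Gamma(C_i)\to\bigoplus_iR\Gamma(x_i),$$
where the last map sends $(a_i)$ to $(a_i|_{x_i}-a_{i-1}|_{x_i})$. Omitting the last term defines $R\Gamma(X,\coprod C_i)$, which makes sense for any finite family of curves.

Points contribute nothing to $F^1$, so
$$F^1H^2_{\rm dR}(X,\gamma)=F^1H^2_{\rm dR}(X,\textstyle\coprod C_i). \tag{3.2.1}$$
An element of this group lifting $\omega$ is represented by $\mathcal T$ together with global sections $s_i$ of the torsors $\mathcal T_{C_i}$.

A *small polygon* is a polygon equipped with open discs $\Delta_i\subset C_i^{\rm an}\cap U$ containing $x_i$ and $x_{i+1}$. The de Rham complex of the diagram $(U,\Delta_i,x_i)$ is quasi-isomorphic to $\mathbb Q_p\to\mathbb Q_p^m\to\mathbb Q_p^m$, whose $H^2$ is $\mathbb Q_p$. Restriction thus defines a functional
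$$I_\gamma:H^2_{\rm dR}(X,\gamma)\to\mathbb Q_p.$$
Trivializing $\mathcal T$ by $s_U$ and taking primitives on the discs gives
$$I_\gamma(\mathcal T,(s_i))=\pm\sum_i\int_{x_i}^{x_{i+1}}(s_i-s_U). \tag{3.2.2}$$
We call a small polygon *good* if $I_\gamma$ belongs to $D_{\rm cris}(H^2(\overline X,\overline\gamma;\mathbb Q_p)^\vee)^{\varphi=1}$.

**Lemma 3.2.1.** *Let $(\gamma_b)$ be an algebraic family of polygons over a smooth variety $T$. Suppose that at $b_0\in T(\mathbb Q_p)$ all vertices equal $x$. Then $\gamma_b$, with discs of a fixed small radius, is good for all $b\in T(\mathbb Q_p)$ near $b_0$.*

*Proof.* Over a small closed polydisc $T'$ around $b_0$, the $i$-th family of sides contains a product (open disc)$\times T'$ that maps into $U$ and contains both vertex sections. Restriction to the resulting analytic diagram over $T'$ commutes with the Gauss–Manin connections. The relative $H^2$ of that diagram is $\mathcal O_{T'}$ with the trivial connection. Hence $b\mapsto I_{\gamma_b}$ is horizontal.

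At $b_0$, the diagram whose terms are all the point $x$ maps to $(X,\gamma_{b_0})$. This map of algebraic diagrams induces a Galois-equivariant map $H^2(\overline X,\overline\gamma_{b_0};\mathbb Q_p)\to\mathbb Q_p$, whose de Rham realization is $I_{\gamma_{b_0}}$. So $\gamma_{b_0}$ is good. Now apply Theorem 2.3.1 to the local system $b\mapsto H^2(\overline X,\overline\gamma_b;\mathbb Q_p)^\vee$. ∎

### 3.3 Sections along curves

**Lemma 3.3.1.** *One can choose a global section $s_C$ of $\mathcal T_C$ for every smooth $C\in|H|(\mathbb Q_p)$ so that, with $\eta_C=s_C-s_U$,*
$$\sum_i\int_{x_i}^{x_{i+1}}\eta_{C_i}=0\quad\text{for every good polygon.} \tag{3.3.1}$$

*Proof.* Let $\Sigma$ be a finite set of smooth members of $|H|$, with union $\Gamma$. Since $c|_\Gamma=0$, the class $c$ lifts to $H^3(X,\Gamma;\mathbb Q_p(1))$. The image of the lift in geometric cohomology comes from $H^2(\overline\Gamma,\mathbb Q_p(1))=\mathbb Q_p^\Sigma$, because $c$ vanishes on $\overline X$. This space is spanned by classes of line bundles on $\Gamma$. We can therefore modify the lift so that its geometric image is zero. It then defines a lift of $c$ to
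$$H^1(\mathbb Q_p,H^2(\overline X,\overline\Gamma;\mathbb Q_p(1))).$$

Push this class forward to the cohomology of $(X,\coprod_{C\in\Sigma}C)$ and apply $\exp^*$. We obtain a lift of $\omega$, represented by sections $(s_C)_{C\in\Sigma}$.

Let $\gamma$ be a good polygon with sides in $\Sigma$. The same class also maps to $H^1(\mathbb Q_p,H^2(\overline X,\overline\gamma;\mathbb Q_p(1)))$. By functoriality and (3.2.1), the dual exponential of its image there is $(\mathcal T,(s_{C_i}))$. Now (2.2.1) and (3.2.2) give (3.3.1) for $\gamma$.

Thus, for each $\Sigma$, the solutions $(s_C)_{C\in\Sigma}$ form a nonempty affine space of finite dimension. A filtered inverse limit of such spaces under affine maps is nonempty. ∎

### 3.4 An analytic section

**Lemma 3.4.1.** *There are a point $y\in U(\mathbb Q_p)$ and a flat analytic section $\hat s$ of $\mathcal T$ near $y$ with the following property. For all $C$ in a nonempty $p$-adically open set of smooth members of $|H|$ through $y$, the sections $\hat s|_C$ and $s_C$ have the same germ at $y$.*

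*Proof.* Let $D_t\in |H|$ be the curve $v=t$, which is smooth for small $t$. Choose distinct $a_0=0,a_1,\dots,a_g\in\mathbb Z_p$ such that the curves $L_j\in|H|$ given by $u=a_jv$ are smooth. We first show that $s_{D_t}$ is analytic in $t$ for small $t\ne0$.

The classes of the torsors $\mathcal T_{D_t}$ form a section of the line bundle $t\mapsto H^1(D_t,\Omega^1)$. This section vanishes at all rational points, hence identically. So there are sections $\sigma_t$ of $\mathcal T_{D_t}$ depending algebraically on $t$ near $0$. Since $x$ is not a Weierstrass point, there is also an algebraic family of bases of $H^0(D_t,\Omega^1)$ of the form
$$\theta_k(t)=(u^{k-1}+O(u^g))\,du\qquad(1\le k\le g).$$
Write $s_{D_t}=\sigma_t+\sum_k\mu_k(t)\theta_k(t)$.

By Lemma 3.2.1, the triangle with vertices $x,(0,t),(a_jt,t)$ and sides $L_0,D_t,L_j$ is good for small $t$. Its equation (3.3.1) reads
$$\sum_k\mu_k(t)\int_0^{a_jt}\theta_k(t)=\int_x^{(a_jt,t)}\eta_{L_j}-\int_x^{(0,t)}\eta_{L_0}-\int_0^{a_jt}(\sigma_t-s_U)\qquad(1\le j\le g).$$
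The right side is analytic in $t$. The coefficient of $\mu_k(t)$ is $t^k(a_j^k/k+O(t))$, and the matrix $(a_j^k)_{1\le j,k\le g}$ is invertible. Hence, for small $t\ne0$, each $\mu_k(t)$ is given by a convergent Laurent series.

It follows that
$$f(u,t)=\int_x^{(0,t)}\eta_{L_0}+\int_{(0,t)}^{(u,t)}\eta_{D_t}$$
is analytic at the points near $x$ with $t\ne0$.

Now let $C\in|H|$ be near $L_1$, and let $y=(u,t)$ and $y'=(u',t')$ be rational points of $C$ near $x$. Consider the quadrilateral with vertices $(0,t),(0,t'),y',y$ and sides $L_0,D_{t'},C,D_t$. These quadrilaterals form an algebraic family whose base is smooth at the member with $C=L_1$ and all vertices at $x$. By Lemma 3.2.1 they are good near that member, so
$$\int_y^{y'}\eta_C=f(y')-f(y).$$
Fix $y\in L_1(\mathbb Q_p)$ near $x$ with $y\neq x$. Then $\eta_C=df|_C$ near $y$ for all $C$ through $y$ close to $L_1$. Take $\hat s=s_U+df$. ∎

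### 3.5 Proof of Proposition 3.1.3

We show that $\hat s$ extends to a global algebraic section.

*Step 1: all curves through $y$.* Let $T_y$ be the irreducible variety of smooth members of $|H|$ through $y$, and let $n>2g-2$. The torsor $\mathcal T_C$, trivialized by $\hat s$ along the divisor $ny$, has a class in $H^1(C,\Omega^1_C(-ny))$. This class vanishes exactly when some global section of $\mathcal T_C$ agrees with $\hat s$ along $ny$, and such a section is unique.

These classes form an algebraic section of a vector bundle on $T_y$. By Lemma 3.4.1 it vanishes on a Zariski dense set, hence everywhere. Letting $n$ grow, we find that for every scheme-theoretic point $C$ of $T_y$ the formal section $\hat s|_C$ extends to a global section of $\mathcal T_C$.

*Step 2: rationality.* Let $\psi_0,\psi_1,\psi_2$ be general sections of $\mathcal O(H)$ vanishing at $y$, and put $\lambda_i=\psi_i/\psi_0$. Let $s_0$ be an algebraic section of $\mathcal T$ near $y$, and consider the formal $1$-form $\alpha=\hat s-s_0$.

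The generic member of the pencil $\lambda_i$ has function field $\mathbb Q_p(X)$. The ring $\widehat{\mathcal O}_{X,y}$ embeds in its completed local ring at $y$, since suitable coordinates at $y$ become $(\tau,\lambda_i\tau)$. By Step 1, the restriction of $\alpha$ to this curve is rational. Equivalently, $\alpha\wedge d\lambda_i$ is a rational $2$-form on $X$. As $d\lambda_1\wedge d\lambda_2\ne0$, the form $\alpha$ is rational. Thus $\hat s$ is the germ of a rational section $s$ of $\mathcal T$, and $\kappa(s)=0$.

*Step 3: regularity.* Let $\zeta\in X$ be a point of codimension one. Choose the $\psi_i$ general enough that $\lambda_1,\lambda_2$ are regular at $\zeta$ and nonconstant on its closure, and that $d\lambda_1,d\lambda_2$ is a basis of $\Omega^1_{X,\zeta}$. Write
$$s=s_1+h_1\,d\lambda_1+h_2\,d\lambda_2$$
with $s_1$ a section regular at $\zeta$. The ring $\mathcal O_{X,\zeta}$ is a local ring of the generic member of the pencil $\lambda_1$, and $s$ is regular on that curve by Step 1. Hence $h_2\in\mathcal O_{X,\zeta}$. By symmetry $h_1\in\mathcal O_{X,\zeta}$.

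So $s$ is regular in codimension one, hence on all of $X$. It is a global flat section of $\mathcal T$, and $\omega=0$. This proves Proposition 3.1.3 and Theorem 3.1.1. ∎

## 4. Products of curves

### 4.1 Conditions (A) and (B)

For nonzero abelian varieties $A,B$ over a field $F$ of characteristic zero, we consider the following conditions.

**(A)** No nonzero isogeny factor of $A_{\overline F}$ is defined over $\overline{\mathbb Q}$.

**(B)** $B_{\overline F}$ is defined over $\overline{\mathbb Q}$, and each of its simple factors has dimension greater than $\dim A$.

Both conditions are insensitive to extension of $F$.

### 4.2 Vanishing of the regulator

**Proposition 4.2.1.** *Let $S$ be a smooth connected $\mathbb Q$-variety. Let $A,B$ be abelian schemes over $S$ whose generic fibres satisfy* (A) *and* (B). *Then $H^1(S,V_\ell A\otimes V_\ell B)=0$ for every prime $\ell$.*

*Proof.* Restriction to an open subset or a finite étale cover is injective on $H^1$. We may therefore assume that $S$ is geometrically connected over a number field $k$ and that $B=B_0\times_kS$. We enlarge $k$ freely.

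By (A) and the Lang–Néron theorem, $A(\overline k(S))$ is finitely generated. Hence $H^0(\overline S,V_\ell A)=0$, and inflation–restriction embeds our group in
$$\mathrm{Hom}_{G_k}\big((V_\ell B_0)^\vee,\ H^1(\overline S,V_\ell A)\big).$$

By the Lefschetz theorem there is a smooth curve $T\subset S$ with $\pi_1(\overline T)\to\pi_1(\overline S)$ surjective. Restriction to $\overline T$ is injective on $H^1$. Replace $T$ by a finite étale cover, so that $A$ has semistable reduction on the smooth compactification $j:T\to T^c$ and the boundary points are $k$-rational. There is an exact sequence
$$0\to H^1(\overline T{}^c,j_*V_\ell A)\to H^1(\overline T,V_\ell A)\to\bigoplus_{s\in T^c\setminus T}(V_\ell A)_{I_s}(-1),$$
where $I_s$ is the inertia group at $s$.

The left term is pure of weight $0$ [D2]. Let $A_s$ be the abelian part of the reduction at $s$. Then $(V_\ell A)_{I_s}(-1)$ contains $V_\ell A_s(-1)$, of weight $1$, with quotient of weight $2$. Since $(V_\ell B_0)^\vee\cong V_\ell B_0(-1)$ has weight $1$, a nonzero element of our group gives a nonzero $G_k$-map $V_\ell B_0\to V_\ell A_s$ for some $s$.

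By Faltings' theorem [F], it follows that $\mathrm{Hom}(B_0,A_s)\ne0$. But $\dim A_s\le\dim A$, which contradicts (B). ∎

Now let $C_1,C_2$ be smooth projective curves over $K$, and put $X=C_1\times C_2$. Let $A$ and $B$ be quotients over $K$ of their respective Jacobians, satisfying (A) and (B). By the Künneth formula and Poincaré reducibility,
$$M_\ell=V_\ell A\otimes V_\ell B$$
is a direct summand of $W_\ell$.

**Corollary 4.2.2.** *For every $\ell$, the image of $R_\ell$ in $H^1(K,M_\ell)$ is zero.*

*Proof.* An element $\xi\in\mathrm{CH}^2(X,1)$, together with the curves and the two quotient maps, is defined over a finitely generated subfield of $K$. Spread these data out over a smooth $\mathbb Q$-variety $S$. We get a class in $H^3(X_S,\mathbb Q_\ell(2))$. Its image in $H^0(S,V_\ell\mathrm{Alb})\subset H^0(K,V_\ell\mathrm{Alb}_X)=0$ vanishes. By the Leray spectral sequence, the class of $\xi$ in $H^1(K,M_\ell)$ therefore comes from $H^1(S,M_\ell)$, which is zero. ∎

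### 4.3 Infinite torsion in the Chow group of $0$-cycles

**Theorem 4.3.1.** *Keep this notation, and put $d=3\dim A\cdot\dim B\cdot[K:\mathbb Q_p]$.*

1. *We have $c_p(X)\ge d$.*
2. *Suppose that $C_1,C_2$ have good reduction, and let $r=\mathrm{rank}\,\mathrm{Hom}(A_{\mathbb F},B_{\mathbb F})$. Then $c_\ell(X)\ge r$ for all $\ell\ne p$.*
3. *If, in (2), $A$ and $B$ are the full Jacobians, then $c_\ell(X)=r$ for $\ell\ne p$. If moreover $p\ge5$, then $c_p(X)\le d+r$.*

*Proof.* (1) By Corollaries 3.1.2 and 4.2.2, it suffices to show that $\dim H^1_e(K,M_p)=d$. The space $D_{\rm dR}(M_p)/F^0$ has $\mathbb Q_p$-dimension $d$, so we need $D_{\rm cris}(M_p)^{\varphi=1}=0$.

The modules $D_{\rm pst}(V_pA)$ and $D_{\rm pst}(V_pB)$ have Frobenius weights in $\{0,-1,-2\}$, and the monodromy operator $N$ is injective on their weight $0$ parts [CI]. The weight $0$ part of $D_{\rm pst}(M_p)$ is the tensor product of these parts, and $N\otimes1+1\otimes N$ is injective on it. Hence no nonzero vector is fixed by $\varphi$ and killed by $N$.

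(2) Let $\mathcal X$ be the product of the smooth models, and let $Y$ be its special fibre. By weights, $\rho$ is an isomorphism for every $\ell$. For $\ell\ne p$, the residue map and Tate's theorem [T] give
$$H^3(X,\mathbb Q_\ell(2))\cong H^2(\overline Y,\mathbb Q_\ell(1))^{G_{\mathbb F}}=\mathrm{Pic}(Y)\otimes\mathbb Q_\ell,\qquad \dim H^1(K,M_\ell)=r.$$

We now argue as in [AS]. The residue is compatible with the map $\partial$ in the localization sequence
$$\mathrm{CH}^2(X,1;\mathbb Z/\ell^n)\xrightarrow{\ \partial\ }\mathrm{Pic}(Y)/\ell^n\to\mathrm{CH}^2(\mathcal X)/\ell^n.$$
By [SS1], the last group injects into $H^4(\mathcal X,\mathbb Z/\ell^n(2))=H^4(Y,\mathbb Z/\ell^n(2))$. The composite map from $\mathrm{Pic}(Y)/\ell^n$ is cup product with the class of the normal bundle of $Y$, which is trivial. So $\partial$ is onto, and $N_\ell=H^3(X,\mathbb Q_\ell(2))$. Now apply (2.1.1) and Corollary 4.2.2.

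(3) Here $W_\ell=\mathbb Q_\ell(1)^2\oplus M_\ell$. By Kummer theory, the products of elements of $K^\times$ with the fibres of the two projections span $H^1(K,\mathbb Q_\ell(1)^2)$. Hence $N_\ell/R_\ell$ embeds in $H^1(K,M_\ell)$ for all $\ell$. This settles the case $\ell\ne p$.

Let $p\ge5$, let $j:X\to\mathcal X$ be the inclusion, and let $\mathcal O$ be the local ring of $\mathcal X$ at a point of $Y$. We have $\mathrm{CH}^2(\mathcal O,1;\mathbb Z/p^n)=0$ by [G], and $\mathrm{Pic}(\mathcal O\otimes\mathbb F)=0$. By localization, $\mathrm{CH}^2(\mathcal O[1/p],1;\mathbb Z/p^n)=0$. So classes in $NH^3(X,\mathbb Z/p^n(2))$ vanish locally on $\mathcal X$, and they lie in the subgroup $H^3(\mathcal X,\tau_{\le2}Rj_*\mathbb Z/p^n(2))$.

For $p\ge5$, the limit of these subgroups, tensored with $\mathbb Q$, has image $H^1_g(K,W_p)$ [SS2, Theorem 2.2.1]. Thus $N_p/R_p\subset H^1_g(K,M_p)$. By [BK, §3], this space has dimension $d+\dim D_{\rm cris}(M_p^\vee(1))^{\varphi=1}$. The last term equals $r$ by Tate's theorem for Dieudonné modules. ∎

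Theorem 1.0.1 is the case $A=E$, $B=J$.

### 4.4 Examples

We use the classical fact that, for an odd prime $q$, the Jacobian of $y^2=x^q+1$ is absolutely simple of dimension $(q-1)/2$.

**Corollary 4.4.1.** *Let $E$ be the Tate curve $\mathbb G_m/p^{\mathbb Z}$ over $\mathbb Q_p$, and let $C$ be the curve $y^2=x^5+1$. Then $c_p((E\times C)_K)\ge6[K:\mathbb Q_p]$ for every finite extension $K/\mathbb Q_p$.*

*Proof.* A Tate curve with algebraic period has transcendental $j$-invariant [BDGP]. ∎

**Corollary 4.4.2.** *Let $C_1/K$ be a smooth projective curve such that $\overline C_1$ is not defined over $\overline{\mathbb Q}$. Then there is a curve $C_2$ over $\mathbb Q$ such that $\mathrm{CH}_0(C_1\times C_{2,K})[p^\infty]$ is infinite.*

*Proof.* Divide the geometric Jacobian of $C_1$ by the sum of its abelian subvarieties defined over $\overline{\mathbb Q}$. This sum is Galois stable, so the quotient descends to an abelian variety $A/K$. It satisfies (A), and it is nonzero by Torelli's theorem. Take $C_2:y^2=x^q+1$ with $q$ a prime greater than $2\dim A+1$. ∎

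**Corollary 4.4.3.** *For every $p$ there are an elliptic curve $E/\mathbb Q_p$ and a genus two curve $C/\mathbb Q$ such that $\mathrm{CH}_0(E\times C_{\mathbb Q_p})$ contains $\mathbb Q/\mathbb Z$. The same holds for the abelian threefold $E\times J_{\mathbb Q_p}$, where $J$ is the Jacobian of $C$.*

*Proof.* Choose a genus two curve over $\mathbb F_p$ that has a rational point and covers an elliptic curve $E_0$. For odd $p$ take $y^2=f(x^2)$, with $f$ a separable cubic and $f(0)=1$. For $p=2$ take the smooth model of $y^2+y=(x^2+x)^3$.

Lift it to a curve $C/\mathbb Q$ with good reduction at $p$. By imposing congruences at other primes, we can arrange that its Weierstrass polynomial has Galois group $S_5$ or $S_6$. Then $J$ is absolutely simple [Z]. The lifts of $E_0$ to $\mathbb Z_p$ have uncountably many $j$-invariants, so one of them, $E$, has transcendental $j$-invariant. Here $r\ge1$, and Theorem 1.0.1 gives $c_\ell\ge1$ for all $\ell$.

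Finally, work over $\mathbb Q_p$ and embed $C$ in $J$ by a rational point $P$. The normalized Poincaré divisor $\mathcal P$ on $J\times C$ restricts to $\Delta-C\times P-P\times C$ on $C\times C$. The correspondence $\mathrm{id}_E\times(P\times C)$ kills $0$-cycles. So $\mathrm{id}_E\times(\mathcal P+J\times P)$ is a left inverse of $\mathrm{CH}_0(E\times C)\to\mathrm{CH}_0(E\times J)$. ∎
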